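\documentclass[12pt]{amsart}

\usepackage{fullpage, amsmath, amssymb, mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\numberwithin{equation}{section}

\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bF{\mathbb{F}}
\def\bP{\mathbb{P}}
\def\bC{\mathbb{C}}
\def\Qlb{\overline{\mathbb{Q}}_\ell}
\def\Qpb{\overline{\mathbb{Q}}_p}
\def\Kb{\overline{K}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
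\def\fU{\mathfrak{U}}
\def\ol{\overline}
\def\sExt{\mathcal{E}xt}
\def\sHom{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Rig}{Rig}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Finiteness of cohomologically rigid local systems in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rigid local system, crystal, convergent isocrystal, companion, non-liftable variety.}

\begin{abstract}
In characteristic zero, a smooth projective variety has finitely many cohomologically rigid local systems of given rank and determinant, because they are isolated points of the Betti moduli space. In positive characteristic no such moduli space is known. We show that the finiteness still holds for every smooth projective variety, with a bound that is independent of $\ell$ and uniform in families. It also holds on open varieties, for local systems whose monodromy at infinity is killed by a fixed, possibly wild, cover. The proof passes to crystalline companions. It rests on the fact that the convergent isocrystals of given rank fit into finitely many families over noetherian rings, whether or not the variety lifts to characteristic zero.
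\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. An irreducible $\Qlb$-local system $L$ on $X$ is {\it cohomologically rigid} if $H^1(X,\End^0L)=0$, where $\End^0L$ is the local system of endomorphisms of trace zero. Denote by $\Rig_\ell(X,r,m)$ the set of isomorphism classes of such $L$ of rank $r$ with $(\det L)^{\otimes m}$ trivial.

In characteristic zero this set is finite, since it consists of isolated points of a scheme of finite type built from the topological fundamental group. The arithmetic theory of rigid local systems starts from this finiteness, see \cite{Si, EG1, EG2}. In characteristic $p$ one only has the profinite fundamental group. Its representations are spread over the deformation spaces of the residual representations, and there are in general infinitely many of these. Thus one has:

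\begin{que}\label{que}
Is $\Rig_\ell(X,r,m)$ finite when $k$ has characteristic $p>0$?
\end{que}

If $X$ lifts to characteristic zero, the answer is positive by specialization. However, the fundamental group of a non-liftable variety can fail to have the properties of those from characteristic zero, see \cite{ESS}. Deligne's theorem \cite{EK} gives finiteness for the local systems that descend to a given finite field, and Litt's theorem \cite{Li} for the arithmetic local systems with coefficients in a given finite extension of $\bQ_\ell$. Neither field is bounded a priori on $\Rig_\ell(X,r,m)$. Finite generation of $\pi_1(X)$ is not enough either: for $\ell\ge 7$ the group $\prod_{j\ge 1}\SL_2(W(\bF_{\ell^j}))$ is topologically finitely generated, and each projection is a cohomologically rigid representation. As far as we know, Question \ref{que} has been open for non-liftable $X$. We answer it in general:

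\begin{theorem}\label{thmMain}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$, and let $r,m\geq 1$. There is an integer $N$ such that $\Rig_\ell(X,r,m)$ has at most $N$ elements for every prime $\ell\neq p$.
\end{theorem}

Since the ground field is arbitrary, a consequence is:

\begin{theorem}\label{thmUnif}
Let $\cX\to S$ be a smooth projective morphism with geometrically connected fibers, where $S$ is noetherian, and let $r,m\ge 1$. Then $|\Rig_\ell(\cX_{\bar s},r,m)|$ is bounded independently of the geometric point $\bar s$ of $S$ and of the prime $\ell$ invertible at $\bar s$.
\end{theorem}

Taking for $S$ an open subset of a Hilbert scheme over $\bZ$, one gets a bound depending only on $r$, $m$, the ambient projective space and the Hilbert polynomial, and not on the characteristic.

Next we address open varieties. Let $U$ be a smooth dense open subset of a normal projective variety $\ol U$ over $k$. An irreducible local system $L$ on $U$ is {\it cohomologically rigid} if the restriction map
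\begin{equation}\label{eqPar}
H^1(U,\End^0L)\longrightarrow \prod_D H^1(I_D,\End^0L)
\end{equation}
is injective. Here $D$ runs over the prime divisors of $\ol U$ outside $U$, and $I_D$ is an inertia group at $D$.

\begin{theorem}\label{thmOpen}
Let $k$ have characteristic $p>0$, and let $Z\to\ol U$ be a finite surjective morphism from a normal variety. Consider the cohomologically rigid $\Qlb$-local systems $L$ on $U$ of rank $r$, with $(\det L)^{\otimes m}$ trivial, whose pullback extends to a local system on $Z$. They form finitely many isomorphism classes, and their number is bounded independently of $\ell\neq p$.
\end{theorem}

The cover $Z$ may be wildly ramified. Hence this does not follow by specialization even when $U$ is an affine space.

These results come from two statements on isocrystals. Let $W=W(k)$ and $K=W[1/p]$. For the notion of a family of crystals see Definition \ref{defFam}.

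\begin{theorem}\label{thmFam}
Let $X$ be as in Theorem \ref{thmMain} and $r\ge 1$. There are finitely many pairs $(A,E)$, with $A$ an adically complete noetherian $W$-algebra and $E$ a family of crystals on $X$ over $A$, such that every convergent $\Kb$-isocrystal of rank $r$ on $X$ is a specialization of one of the families $E$.
\end{theorem}

\begin{theorem}\label{thmIsoc}
Let $X$ be as in Theorem \ref{thmMain}, and let $\delta$ be a convergent $\Kb$-isocrystal of rank one on $X$. Up to isomorphism, there are finitely many convergent $\Kb$-isocrystals $\cE$ of rank $r$ with $\det\cE\simeq\delta$ and $H^1(X,\End^0\cE)=0$.
\end{theorem}

\begin{cor}\label{corFrob}
A convergent $\Kb$-isocrystal $\cE$ on $X$ with trivial determinant and $H^1(X,\End^0\cE)=0$ satisfies $F^{n*}\cE\simeq\cE$ for some $n\ge 1$, where $F$ is the absolute Frobenius.
\end{cor}

For the proof of Theorem \ref{thmFam} we first choose lattices whose reductions form a bounded family of sheaves with connection. This step adapts arguments of Esnault--Shiho \cite{ES}, based on \cite{Lt, La}, to ramified coefficients. The lattices need not be locally free, and there is no lift of $X$ on which to form a moduli space. We therefore view crystals as modules over a sheaf of rings that is flat over $W/p^n$, and we carry out Schlessinger's construction \cite{Sc} along each stratum of the bounded family. This gives the rings $A$. To prove Theorem \ref{thmIsoc} we show that rigid points are isolated for the Zariski topology of $\Spec A[1/p]$. This topology is noetherian although the associated rigid analytic space need not be quasi-compact. Theorem \ref{thmMain} then follows from the existence of crystalline companions, proved by Kedlaya \cite{K3}. The use of $L$-functions and weights to transport cohomological rigidity to a companion is due to Esnault--Groechenig \cite{EG1}.

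For liftable $X$, moduli spaces of isocrystals were constructed by Oh--Shimizu \cite{OS} and by Abe--Yu \cite{AY}. In \cite[1.2.1]{AY} it is asked whether the construction, and the fixed-point formula proved there, can be freed from the lifting. Theorem \ref{thmFam} gives the finite-type property that such a space would have. We do not construct the space itself, and we do not prove the formula.

\section{Notation}\label{secNot}

Varieties are irreducible. Unless mentioned otherwise, $k$ is algebraically closed of characteristic $p>0$. We put $W=W(k)$, $W_n=W/p^n$, $K=W[1/p]$, and we fix an algebraic closure $\Kb$ and an extension $\sigma$ to $\Kb$ of the Frobenius of $K$. We write $K'$ for a finite extension of $K$ in $\Kb$, $O$ for its ring of integers, and $\pi$ for a uniformizer. The residue field of $O$ is $k$.

We let $X\subset\bP^N_k$ be a smooth projective variety of dimension $d\ge 1$. Degrees, slopes $\mu$, and Hilbert polynomials are taken with respect to $\cO_X(1)$. A {\it linear curve} is a smooth curve $C$ cut out on $X$ by $d-1$ hyperplanes. There is one avoiding any given closed subset of codimension $\geq 2$. The Jacobian of $C$ surjects onto the Albanese variety of $X$, hence
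\begin{equation}\label{eqLef}
H^1_{crys}(X/W)\otimes\bQ\longrightarrow H^1_{crys}(C/W)\otimes\bQ\quad\text{is injective.}
\end{equation}

An {\it isocrystal} is a coherent crystal on $X/W$ up to isogeny. A {\it $K'$-isocrystal} is an isocrystal with a $K$-linear action of $K'$, and a {\it $\Kb$-isocrystal} is one obtained by extension of scalars from some $K'$. The $K'$-isocrystals form a Tannakian category, with a fiber functor at every point of $X(k)$, see \cite[\S 1]{DTZ}. We denote by $H^i(X,\cE)$ the rational crystalline cohomology. The group $\Ext^1(\cE,\cE)$ embeds into $H^1(X,\End\cE)$.

The convergent isocrystals form a full tensor subcategory, on which $F^*$ is a $\sigma$-linear auto-equivalence \cite{O1}. Their crystalline cohomology agrees with their convergent, that is rigid, cohomology \cite{O2}. In degree one the latter classifies extensions of convergent isocrystals.

\section{Families of crystals}\label{secFam}

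In this section we set up the deformation theory of crystals on $X$ without using a lift of $X$.

\subsection{Crystals as modules.} Let $\cD_n$ be the structure sheaf of the divided power envelope of $X$ in $\bP^N_{W_n}$. It is a sheaf on $X$. Locally, $X$ has a smooth lift $\fU$ over $W_n$, and $\cD_n$ is a divided power polynomial algebra $\cO_\fU\langle z\rangle$ in $N-d$ variables \cite[3.32]{BO}. Let $\cA_n$ be the sheaf of rings generated by $\cD_n$ and the vector fields of $\bP^N_{W_n}$, subject to the Leibniz rule and the Lie bracket. It is locally free over $\cD_n$, and its modules are the $\cD_n$-modules with integrable connection. In particular, $\cA_n$ is flat over $W_n$.

For a $W$-algebra $R$ with $p^nR=0$, put $\cD_R=\cD_n\otimes_{W_n}R$ and $\cA_R=\cA_n\otimes_{W_n}R$. By \cite[6.6]{BO}, the quasi-coherent crystals on $X/W_n$ with an action of $R$ are the $\cA_R$-modules that are quasi-coherent over $\cD_n$ and have quasi-nilpotent connection. These two conditions are stable under extensions. Such a module $E$ is locally $E_\fU\langle z\rangle$, where $E_\fU$ is the value of the crystal on $\fU$, and the $\partial/\partial z_i$ act only on the variables $z$.

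\begin{defn}\label{defFam}$\;$

(1) Let $R$ be a noetherian $W$-algebra in which $p$ is nilpotent. A {\it family over $R$} is a crystal $E$ as above such that each $E_\fU$ is of finite type over $\cO_\fU\otimes R$ and flat over $R$.

(2) Let $A$ be a noetherian $W$-algebra, complete for an ideal $\fm$ containing $p$. A {\it family over $A$} is a compatible system of families over the rings $A/\fm^j$.

(3) A {\it point} of $A$ is a continuous $W$-algebra map $s:A\to O$, for some $K'$. The {\it specialization} of a family $E$ at $s$ is the $K'$-isocrystal $\cE_s=(E\otimes_{A,s}O)\otimes\bQ$.
\end{defn}

If $pR=0$, a family over $R$ is the same as an $R$-flat coherent sheaf $E_X$ on $X\times\Spec R$ with an integrable relative connection of nilpotent $p$-curvature. A family over $O$ is the same as a $p$-torsion-free coherent crystal with an action of $O$.

\subsection{Ext groups.} These are taken in the category of all $\cA_R$-modules. If $E'$ is a family over $R$ and $N$ is an $\cA_{R'}$-module for an $R$-algebra $R'$, then flatness gives
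\begin{equation}\label{eqAdj}
\Ext^i_{\cA_R}(E',N)=\Ext^i_{\cA_{R'}}(E'\otimes_RR',N).
\end{equation}

\begin{lemma}\label{lemPerf}
Let $E',E$ be families over $R$, with $p$ nilpotent in $R$. Then $\cK=\RHom_{\cA_R}(E',E)$ is a perfect complex of $R$-modules of Tor-amplitude in $[0,3d]$, and
$$\Ext^i(E',E\otimes_RM)=H^i(\cK\otimes_R^LM)$$
for every finite $R$-module $M$. If $pR=0$, the formation of $\cK$ commutes with localization of $R$.
\end{lemma}
\begin{proof}
We show first that $\Ext^i(E',E\otimes M)$ is a finite $R$-module, and that it vanishes for $i\notin[0,3d]$. By d\'evissage and (\ref{eqAdj}) we can assume $pR=0$.

Injective $\cA_R$-modules are injective over $\cD_R$. Resolving $E'$ by its Spencer complex $\cA_R\otimes_{\cD_R}(\Lambda^\bullet T_{\bP^N}\otimes E')$, one obtains a spectral sequence
$$\mathbb H^i\big(X,\ \sExt^j_{\cD_R}(E',E\otimes M)\otimes\Omega^\bullet_{\bP^N}\big)\ \Longrightarrow\ \Ext^{i+j}(E',E\otimes M).$$
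Locally $E'_X$ has a resolution by finite free modules, so that
$$\sExt^j_{\cD_R}(E',E\otimes M)=\cF^j\langle z\rangle,\qquad \cF^j=\sExt^j_{\cO_X\otimes R}(E'_X,E_X\otimes M).$$
By the divided power Poincar\'e lemma in the variables $z$, restriction to $X$ identifies the initial terms with the relative de Rham cohomology groups $H^i_{dR}(X\times\Spec R/R,\cF^j)$. The sheaves $\cF^j$ are coherent. They vanish for $j>d$, since $E'_X$ is $R$-flat and $X$ is smooth. Hence the initial terms are finite over $R$, commute with localization, and vanish unless $i\le 2d$ and $j\le d$. This proves the assertion, and the last claim of the lemma.

The natural map $\cK\otimes^LM\to\RHom(E',E\otimes M)$ is an isomorphism if $M$ is free. For general $M$, truncate a resolution by finite free modules after $n$ steps. The remaining syzygy contributes to both sides only in degrees $\le 3d-n$. Since $n$ is arbitrary, the map is an isomorphism. Thus $\cK$ has finite cohomology modules and Tor-amplitude in $[0,3d]$, so it is perfect.
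\end{proof}

\begin{lemma}\label{lemQ}
Let $E',E$ be families over a complete ring $A$ as in Definition \ref{defFam} (2). There is a finite $A$-module $Q$ such that, functorially in the finite $A$-module $M$,
$$\Hom(E',E\otimes_AM)=\Hom_A(Q,M).$$
On the left side one takes compatible systems of morphisms modulo the powers of $\fm$.
\end{lemma}
\begin{proof}
Over $A/\fm^j$ the complex of Lemma \ref{lemPerf} is represented by finite projective modules $\cK^0\to\cK^1\to\cdots$. Hence $Q_j=\operatorname{coker}(\cK^{1\vee}\to\cK^{0\vee})$ represents our functor on finite $A/\fm^j$-modules. By Yoneda's lemma, $Q_{j+1}/\fm^jQ_{j+1}=Q_j$. Take $Q=\varprojlim Q_j$.
\end{proof}

\subsection{Deformations.} By a {\it small extension} we mean surjections $R'\to R\to R_0$ of noetherian $W$-algebras in which $p$ is nilpotent, such that $I=\ker(R'\to R)$ is killed by $\ker(R'\to R_0)$.

\begin{lemma}\label{lemObs}
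Given a small extension, let $E$ be a family over $R$ and $E_0=E\otimes_RR_0$. There is a class $o(E)\in\Ext^2(E_0,E_0\otimes I)$ that vanishes if and only if $E$ lifts to a family over $R'$. In that case the isomorphism classes of lifts form a torsor under $\Ext^1(E_0,E_0\otimes I)$. The class and the action are compatible with morphisms of small extensions.
\end{lemma}
\begin{proof}
This is the usual theory for flat modules, cf. \cite[IV.3.1]{Il}. It applies because $\cA_{R'}$ is flat over $R'$. Indeed, put $N=I\otimes_RE=E_0\otimes I$. We have $\mathcal{T}or_1^{R'}(R,E)=N$, so change of rings gives an exact sequence
$$0\to\Ext^1_{\cA_R}(E,N)\to\Ext^1_{\cA_{R'}}(E,N)\to\Hom(N,N)\to\Ext^2_{\cA_R}(E,N).$$
By the local flatness criterion, the $R'$-flat lifts of $E$ are the extensions that map to the identity of $N$. They are families, being extensions of $E$ by $N$. Let $o(E)$ be the image of the identity, and use (\ref{eqAdj}). The sequence is functorial.
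\end{proof}

The next statement is a form of Schlessinger's theorem in which the residue field is replaced by a smooth base.

\begin{prop}\label{propHull}
Let $A_0$ be a smooth integral $k$-algebra, and let $G$ be a family over $A_0$ such that all the modules $H^i=\Ext^i(G,G)$ are free. There are a noetherian $W$-algebra $A$, complete for an ideal $\fm\ni p$ with $A/\fm=A_0$, and a family $E$ over $A$ lifting $G$, with the following property. If $E'$ is a family over some $O$, and $E'\otimes_Ok$ is isomorphic to the fiber of $G$ at $a:A_0\to k$, then $E'\simeq E\otimes_{A,s}O$ for some point $s$ of $A$.
\end{prop}
\begin{proof}
By Lemma \ref{lemPerf}, $\Ext^i(G,G\otimes M)=H^i\otimes M$ for all finite $A_0$-modules $M$. Choose bases of $H^1$ and $H^2$. Let $h$ be the rank of $H^1$, and write $(e_\nu)$ for the basis of $H^2$. Let $\widetilde A_0$ be a $p$-adically complete formally smooth lift of $A_0$ to $W$, and put
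$$T=\widetilde A_0[[y_1,\ldots,y_h]],\qquad \fm=(p,y_1,\ldots,y_h),\qquad J_1=(p)+(y_1,\ldots,y_h)^2.$$
Then $T/J_1=A_0\oplus(H^1)^\vee$. Let $E_1$ be the lift of $G$ to $T/J_1$ that differs from the constant lift by the identity element of $H^1\otimes(H^1)^\vee$.

Suppose that a family $E_j$ over $T/J_j$ has been constructed. Its obstruction for the small extension $T/\fm J_j\to T/J_j\to A_0$ can be written
$$o(E_j)=\sum_\nu e_\nu\otimes f_{j,\nu}\in H^2\otimes J_j/\fm J_j,\qquad f_{j,\nu}\in J_j.$$
Let $J_{j+1}$ be generated by $\fm J_j$ and the $f_{j,\nu}$. Then $E_j$ lifts to a family $E_{j+1}$ over $T/J_{j+1}$.

For $j\ge 2$, functoriality of the obstruction gives $f_{j,\nu}\equiv f_{j-1,\nu}$ modulo $\fm J_{j-1}$. Hence $J_j=J_{j+1}+\fm J_{j-1}$. Since $J_1\subset\fm$ and $\fm J_j\subset J_{j+1}$, it follows by induction that $J_j\subset J_{j+1}+\fm^j$ for all $j$. Therefore
$$A=\varprojlim T/(J_j+\fm^j)$$
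is a quotient of $T$ with $A/\fm^j=T/(J_j+\fm^j)$, and the $E_j$ define a family $E$ over $A$.

Let now $E'$ and $a$ be given, and put $O_n=O/\pi^n$. We construct compatible maps $s_n:A\to O_n$ and isomorphisms $s_n^*E\simeq E'\otimes O_n$, starting from $s_1=a$. Given $s_n$, lift $T\to A\to O_n$ to a map $\psi:T\to O_{n+1}$, using formal smoothness. Take $j>n$. Then $\psi(\fm^j)=0$, $\psi(J_j)\subset(\pi^n)$, and $\psi(\fm J_j)=0$. So the obstruction to lifting $s_n^*E$ to $O_{n+1}$ is
$$\sum_\nu e_\nu(a)\otimes\psi(f_{j,\nu}).$$
It vanishes because $E'$ provides a lift. The $e_\nu(a)$ form a basis of $H^2\otimes_{a}k$, hence $\psi(J_{j+1})=0$ and $\psi$ factors through $A$.

The lifts $\psi^*E$ and $E'\otimes O_{n+1}$ differ by a class $c\,\pi^n$, with $c=(c_i)\in H^1\otimes_ak=k^h$. Replace each $\psi(y_i)$ by $\psi(y_i)+c_i\pi^n$. This changes $\psi$ by $\pi^n\partial$, where $\partial:T\to k$ is a derivation vanishing on $J_1$. Hence the new map still factors through $A$. It changes the lift $\psi^*E$ by $\pi^n$ times the class of the first-order deformation of the fiber in the direction $\partial$. That class is $c$, by the choice of $E_1$. So we can take the new map as $s_{n+1}$, and $s=\varprojlim s_n$.
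\end{proof}

\section{Lattices}\label{secLat}

The goal of this section is Theorem \ref{thmFam}. A {\it lattice} of a $K'$-isocrystal $\cE$ is a family $E$ over $O$ with $E\otimes\bQ\simeq\cE$. Lattices always exist. The {\it reduction} $\ol E=E\otimes_Ok$ is a coherent sheaf on $X$ with connection. For $K'=K$ the arguments in the next three lemmas go back to \cite{ES}. We include them because the ramification of $K'$ is not bounded in our application.

\begin{lemma}\label{lemDeg}
If $E$ is a family over $O$ and $\ol E$ is torsion-free, then $\deg\ol E=0$.
\end{lemma}
\begin{proof}
Choose a linear curve $C$ along which $\ol E$ is locally free, and a smooth projective lift $\widetilde C$ of $C$ over $O$. The crystal $E|_C$ is locally free, so it defines a vector bundle with connection on $\widetilde C$. This bundle has degree zero, since the generic fiber of $\widetilde C$ has characteristic zero.
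\end{proof}

\begin{lemma}\label{lemHilb}
If $E$ is a lattice of a convergent $K'$-isocrystal $\cE$ of rank $r$, then $\ol E$ has the Hilbert polynomial of $\cO_X^{\oplus r}$.
\end{lemma}
\begin{proof}
As in the Brauer--Nesbitt theorem, the class $[\ol E]\in K_0(X)$ does not depend on the lattice. For every $n$ we can write $\cE=F^{n*}\cE_n$, and the ring $K'$ acts on $\cE_n$ since $F^*$ is an equivalence. Represent $\cE_n$ by a $p$-torsion-free crystal $E_n$ stable under $O$. Frobenius is flat, so $F^{n*}E_n$ is a lattice of $\cE$, and $[\ol E]=F^{n*}[E_n/\pi E_n]$.

Now $F^*$ multiplies $\ch_i$ by $p^i$. Hence for $i>0$ the intersection numbers of $i!\,\ch_i(\ol E)$ with integral cycles are divisible by all powers of $p$, so they vanish. The claim follows from the Riemann--Roch theorem.
\end{proof}

\begin{lemma}\label{lemLangton}
There is a constant $b=b(X,r)$, independent of $K'$, such that every $K'$-isocrystal of rank $r$ has a lattice $E$ with $\ol E$ torsion-free and $\mu_{\max}(\ol E)\le b$.
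\end{lemma}
\begin{proof}
The bidual of a lattice is a lattice that is reflexive on the local lifts. Its reduction is torsion-free. Start from such a lattice $E_0$. Call {\it subconnection} a nonzero subsheaf stable under the connection. We follow Langton \cite{Lt} to find a lattice whose reduction is torsion-free and has no subconnection of positive slope.

Suppose that $\ol E_n$ has one. Let $B_n$ be the largest subconnection of maximal slope, and $V_n=\ol E_n/B_n$. Then $V_n$ is torsion-free, its subconnections have slope $<\mu(B_n)$, and $\deg V_n<0$ by Lemma \ref{lemDeg}. Put $E_{n+1}=\ker(E_n\to V_n)$. There is an exact sequence
$$0\to V_n\to\ol E_{n+1}\to B_n\to 0,$$
so $\ol E_{n+1}$ is torsion-free. Moreover, either $\mu(B_{n+1})<\mu(B_n)$, or $B_{n+1}$ meets $V_n$ trivially and embeds into $B_n$.

Assume that the process does not stop. After discarding finitely many terms, the slope and the rank of $B_n$ are constant. Then the maps $V_n\to V_{n+1}$ are injections of torsion-free sheaves of the same rank and degree. So the $V_n$ form an increasing chain in $V_0^{\vee\vee}$, and we can assume that these maps are isomorphisms. They are the maps $E_n/E_{n+1}\to E_{n+1}/E_{n+2}$ induced by $\pi$. It follows that $E_n=\pi^nE_0+E_{n+1}$ and that $E_0/E_n$ is flat over $O/\pi^n$. Thus $(E_0/E_n)_n$ is a family over $O$ with reduction $V_0$. This contradicts Lemma \ref{lemDeg}.

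Let $E$ be the resulting lattice, and fix $t\ge 0$ such that $\Omega_X^1$ embeds into a sum of copies of $\cO_X(t)$. A proper nonzero step $V$ of the Harder--Narasimhan filtration of $\ol E$ has positive slope, so it is not a subconnection. Hence there is a nonzero $\cO_X$-linear map $V\to(\ol E/V)(t)$. So consecutive Harder--Narasimhan slopes differ by at most $t\deg X$, and we can take $b=(r-1)t\deg X$.
\end{proof}

\begin{theorem}\label{thmFam2}{\bf ($=$ Theorem \ref{thmFam}.)}
There are finitely many families $E$, over complete noetherian $W$-algebras $A$, such that every convergent $\Kb$-isocrystal of rank $r$ on $X$ is a specialization of one of them. Moreover, one can arrange that each $E$ is locally free of rank $r$ along some linear curve $C$.
\end{theorem}
\begin{proof}
The torsion-free sheaves on $X$ with given Hilbert polynomial and bounded $\mu_{\max}$ form a bounded family \cite[\S 4]{La}. So the reductions given by Lemmas \ref{lemHilb} and \ref{lemLangton} occur in a flat family of torsion-free sheaves over a $k$-scheme of finite type.

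By \cite[7.7.8--7.7.9]{EGA}, the relative connections on this family are parametrized by a $k$-scheme of finite type. Integrability is a closed condition on it. So is the vanishing of all products of $r$ operators of $p$-curvature. This last condition holds for our reductions, because the operators are commuting nilpotent endomorphisms of a torsion-free sheaf of rank $r$. We obtain a $k$-scheme $S$ of finite type carrying a family $G$ of crystals, with torsion-free fibers of rank $r$, among which all our reductions occur.

Every integral closed subscheme of $S$ has a dense affine open subset $\Spec A_0$ with the following properties:
\begin{itemize}
\item $A_0$ is smooth over $k$;
\item the modules $\Ext^i(G,G)$ over $A_0$ are free;
\item $G$ is locally free along $C\times\Spec A_0$ for some linear curve $C$.
\end{itemize}
The second follows from Lemma \ref{lemPerf} and generic freeness. For the third, choose $C$ avoiding the singular locus of one fiber, and use that $C$ is proper. By noetherian induction, finitely many such $\Spec A_0$ cover $S$. Apply Proposition \ref{propHull} to each of them. A flat lift of $G$ is again locally free along $C$.
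\end{proof}

\section{Rigid isocrystals}\label{secIsoc}

We fix one of the triples $(A,E,C)$ from Theorem \ref{thmFam2}. Let $\delta$ be as in Theorem \ref{thmIsoc}. It is defined over a finite extension of $K$, with ring of integers $O_1$. Choose a reflexive, hence invertible, lattice $\delta_0$ of $\delta$ over $O_1$.

Let $\Sigma$ be the set of points $s$ of $A\otimes_WO_1$ that are $O_1$-linear and satisfy
$$\det\cE_s\simeq\delta,\qquad H^1(X,\End^0\cE_s)=0.$$
Let $B$ be the quotient of $A\otimes_WO_1$ by the intersection of the kernels of the $s\in\Sigma$. It is reduced, and $\Sigma$ has dense image in $\Spec B[1/p]$. We keep the notation $E$ for the induced family over $B$.

Fix $s_0\in\Sigma$, with values in $O\supset O_1$, and put $\cE=\cE_{s_0}$. Let $B'=B\otimes_{O_1}O$, and let $\fp$ be the kernel of the $O$-linear extension $B'\to O$ of $s_0$. Let $(R,\fn)$ be the local ring of $B'$ at $\fp$. Its residue field is $K'$. The rings $B'/\fp^j$ are finite over $O$, and $(B'/\fp^j)[1/p]=R/\fn^j$. So for every artinian quotient $\Lambda$ of $R$, the family $E$ defines an isocrystal $\cE_\Lambda$ with a flat action of $\Lambda$. It is a deformation of $\cE$. Lemma \ref{lemQ} computes morphisms into $\cE_\Lambda$ after inverting $p$.

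\begin{lemma}\label{lemDet}
For every artinian quotient $\Lambda$ of $R$, one has $\det\cE_\Lambda|_C\simeq\delta|_C\otimes\Lambda$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lemQ} on the curve $C$ to the families $\delta_0|_C\otimes_{O_1}B$ and $\det(E|_C)$. The resulting $B$-module $Q$ has a one-dimensional fiber at every point of $\Sigma$. So it is cyclic near $s_0$, and its support contains $\Spec B[1/p]$. Since $B$ is reduced, $Q$ is free of rank one near $s_0$. Hence $\Hom_B(Q,\Lambda)\to\Hom_B(Q,K')$ is surjective. That is, an isomorphism $\delta|_C\simeq\det\cE|_C$ lifts to $\Lambda$.
\end{proof}

\begin{lemma}\label{lemTriv}
For every artinian quotient $\Lambda$ of $R$, the identity of $\cE$ lifts to an isomorphism $\cE\otimes\Lambda\simeq\cE_\Lambda$.
\end{lemma}
\begin{proof}
We use induction on the length. Let $\Lambda'\to\Lambda$ have kernel of length one, and suppose that $u:\cE\otimes\Lambda\simeq\cE_\Lambda$ is given. Pulling back the extension $0\to\cE\to\cE_{\Lambda'}\to\cE_\Lambda\to 0$ along $u|_{\cE\otimes 1}$ gives a class
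$$c\in\Ext^1(\cE,\cE)\subset H^1(X,\End\cE),$$
and $u$ lifts to $\Lambda'$ if and only if $c=0$.

In the same way, $\tr(c)|_C$ is the obstruction to lifting $\det(u)|_C$. By Lemma \ref{lemDet}, $\det(u)|_C$ is identified with an automorphism of $\delta|_C\otimes\Lambda$, that is, with a unit of $\Lambda$. A unit lifts to $\Lambda'$. Hence $\tr(c)|_C=0$, and $\tr(c)=0$ by (\ref{eqLef}). Thus $c\in H^1(X,\End^0\cE)=0$.
\end{proof}

\begin{prop}\label{propIsol}
There is a Zariski open neighborhood $\Omega$ of $s_0$ in $\Spec B[1/p]$ such that the $\cE_s$ with $s\in\Omega$ form finitely many isomorphism classes of $\Kb$-isocrystals.
\end{prop}
\begin{proof}
Let $E'$ be the constant family $(E\otimes_{B,s_0}O)\otimes_OB'$. Let $Q$ be the $B'$-module attached by Lemma \ref{lemQ} to $E'$ and $E\otimes_BB'$. The identity of $\cE$ corresponds to a map $u_0:Q\to K'=R/\fn$. By Lemma \ref{lemTriv}, $u_0$ lifts to $R/\fn^j$ for all $j$.

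By the Artin--Rees lemma, applied to a presentation of $Q$, the groups $\Hom(Q,R/\fn^j)$ and $\Hom(Q,R)$ have the same image in $\Hom(Q,R/\fn)$ for $j\gg 0$. So $u_0$ lifts to $R$. Clearing denominators, we find an element of $\Hom(Q,B')$ whose value at $\fp$ is a nonzero multiple of $u_0$. It corresponds to a morphism of families
$$u:E'\longrightarrow E\otimes_BB'$$
whose specialization at $\fp$ is an isomorphism of isocrystals.

Take $x\in C(k)$. The fiber $u_x$ is a map of projective $B'$-modules of rank $r$. It is invertible on an open neighborhood $\Omega'$ of $\fp$ in $\Spec B'[1/p]$. A morphism of isocrystals that is invertible at $x$ is invertible. Hence $u$ specializes to an isomorphism at every point in $\Omega'$.

Let $\Omega$ be the image of $\Omega'$ under the finite \'etale map $\Spec B'[1/p]\to\Spec B[1/p]$. An $O_1$-linear point $s$ in $\Omega$ extends to a point of $B'$ in $\Omega'$, by means of an $O_1$-embedding $\tau:O\to\Kb$. Then $\cE_s\simeq\cE\otimes_{K',\tau}\Kb$, and there are finitely many $\tau$.
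\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIsoc}]
The image of $\Sigma$ in the noetherian space $\Spec B[1/p]$ is quasi-compact. So it is covered by finitely many of the open sets from Proposition \ref{propIsol}. Hence the $\cE_s$ with $s\in\Sigma$ form finitely many isomorphism classes. By Theorem \ref{thmFam2}, finitely many triples $(A,E,C)$ account for all the isocrystals under consideration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corFrob}]
Let $F^*$ act on the coefficients through $\sigma$. It is then a tensor auto-equivalence of the category of convergent $\Kb$-isocrystals. It preserves the rank, the triviality of the determinant, and the vanishing of $H^1(X,\End^0\cE)$. So it permutes the finite set of Theorem \ref{thmIsoc} for trivial $\delta$.
\end{proof}

\section{Rigid local systems}\label{secLoc}

We now pass to $\ell$-adic coefficients and prove the remaining results from the Introduction. Choose a smooth connected $\bF_p$-scheme $S$ of finite type, a dominant map $\Spec k\to S$, and a smooth projective morphism $\cX\to S$ with a section and with $\cX_k=X$. To {\it shrink} $S$ means to replace it by a connected \'etale $S$-scheme through which $\Spec k\to S$ factors.

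\subsection{Spreading out.} Let $L\in\Rig_\ell(X,r,m)$. It is given by a continuous representation $\rho:\pi_1(X)\to\GL_r(O_\lambda)$, where $O_\lambda$ is the ring of integers of a finite extension of $\bQ_\ell$. The two lemmas below are a profinite version of an argument of Simpson \cite[Theorem 4]{Si}.

\begin{lemma}\label{lemWeil}
There is a constant $c$ with the following property. Let $n>2c$, and let $\rho':\pi_1(X)\to\GL_r(O_\lambda)$ be a continuous representation with $\det\rho'=\det\rho$ and $\rho'\equiv\rho$ modulo $\ell^n$. Then $\rho'$ is conjugate to $\rho$ by a matrix congruent to $1$ modulo $\ell^{n-c}$.
\end{lemma}
\begin{proof}
Let $M$ be the module of matrices over $O_\lambda$ of trace zero, with the adjoint action. The group $H^1(X,M)$ is finite, and $H^2(X,M)$ is finitely generated over $O_\lambda$. Hence some $\ell^c$ kills $H^1(\pi_1(X),M/\ell^n)=H^1(X,M/\ell^n)$ for all $n$.

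Write $\rho'(g)=(1+\ell^na(g))\rho(g)$. Modulo $\ell^n$, the function $a$ is a cocycle with values in $M/\ell^n$. So $\ell^ca(g)\equiv g\cdot v-v$ modulo $\ell^n$ for some $v\in M$. The conjugate of $\rho'$ by $1+\ell^{n-c}v$ is then congruent to $\rho$ modulo $\ell^{2n-2c}$. Since $2n-2c>n$, we can iterate and pass to the limit.
\end{proof}

\begin{lemma}\label{lemSpread}
After shrinking $S$, the local system $L$ extends to a local system $\cL$ on $\cX$ with $(\det\cL)^{\otimes m}$ trivial.
\end{lemma}
\begin{proof}
Let $Y\to X$ be a connected finite Galois \'etale cover on which $\rho$ has pro-$\ell$ image. After shrinking $S$, it extends to a Galois cover $\cY\to\cX$ to which the section lifts. Let $\Delta$ be the quotient of $\pi_1(X)$ by the kernel of the map from $\pi_1(Y)$ to its maximal pro-$\ell$ quotient. Then $\rho$ factors through $\Delta$. Apply the split homotopy sequence for pro-$\ell$ fundamental groups \cite[XIII, 4.3--4.4]{SGA} to $\cY\to S$. It shows that $\Gamma=\pi_1(S)$ acts continuously on $\Delta$, and that $\pi_1(\cX)$ maps onto $\Delta\rtimes\Gamma$ compatibly with $\pi_1(X)\to\Delta$.

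As $\gamma\in\Gamma$ tends to $1$, the representation $\rho^\gamma$ tends uniformly to $\rho$. For $\gamma$ close to $1$ it has the same determinant, since $\det\rho$ takes values in the $m$-th roots of unity. So by Lemma \ref{lemWeil}, for $\gamma$ in a small open subgroup $\Gamma'$ we have
$$\rho^\gamma=\tau(\gamma)\,\rho\,\tau(\gamma)^{-1},$$
with $\tau(\gamma)$ close to $1$ and tending to $1$ with $\gamma$. Rescale $\tau(\gamma)$ by a scalar close to $1$ so that its determinant is $1$. By Schur's lemma, $\tau(\gamma)$ is then unique among such matrices close to $1$. Hence $\tau$ is a continuous homomorphism. Together, $\rho$ and $\tau$ define a representation of $\Delta\rtimes\Gamma'$ whose determinant has order dividing $m$.
\end{proof}

\subsection{Companions.} Identify the algebraic closures of $\bQ$ in $\Qlb$ and in $\Qpb$, and fix an embedding $\Qpb\subset\Kb$. We use the following results.

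\begin{theorem}\label{thmComp} (\cite[Theorem 0.1.1]{K3}, \cite[Theorem 3.3.1]{K2})
Let $\cL$ be an irreducible $\Qlb$-local system with determinant of finite order on a smooth connected $\bF_p$-scheme of finite type. Then $\cL$ is pure of weight zero, and its Frobenius characteristic polynomials have algebraic coefficients. There is an overconvergent $F$-isocrystal with coefficients in $\Qpb$ that has the same characteristic polynomials at all closed points. It is unique up to semisimplification.
\end{theorem}

Two objects with the same characteristic polynomials are called {\it companions}. This relation is compatible with tensor products, duals, determinants, and $\End^0$.

\begin{theorem}\label{thmBC} (\cite[Theorems I and II]{DTZ})
Let $f:\cX\to S$ be a smooth proper morphism of smooth $\bF_p$-schemes of finite type, and let $\cG$ be an isocrystal on $\cX$. Then $R^if_{crys*}\cG$ is an isocrystal on $S$. Its formation commutes with base change to any quasi-compact $S$-scheme.
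\end{theorem}

Let $\cG$ be an overconvergent $F$-isocrystal on $\cX$ with coefficients in a finite extension $P\subset\Qpb$ of $\bQ_p$. Its pullback to $X$ is a convergent isocrystal with an action of $K\otimes_{\bQ_p}P$. Extending scalars along $K\otimes_{\bQ_p}P\to\Kb$, we obtain a convergent $\Kb$-isocrystal $\cG_X$ of the same rank as $\cG$.

\begin{lemma}\label{lemVan}
Let $\cF$ be a $\Qlb$-local system on $\cX$ that is pure of weight zero, and let $\cG$ be a crystalline companion. If $H^i(X,\cF)=0$, then $H^i(X,\cG_X)=0$.
\end{lemma}
\begin{proof}
Let $s$ be a closed point of $S$. By smooth and proper base change, $H^i(\cX_{\bar s},\cF)=0$. The restrictions of $\cF$ and $\cG$ to $\cX_s$ have the same $L$-function. By the trace formulas, see \cite{EL} for $\cG$, it is the alternating product of the characteristic polynomials of Frobenius on cohomology. Since $\cX_s$ is smooth and projective, the $j$-th cohomology group is pure of weight $j$ in both theories, by \cite{De} and \cite{K1}. So there is no cancellation in either product, and $H^i(\cX_s,\cG)=0$.

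By Theorem \ref{thmBC}, the isocrystal $R^if_{crys*}\cG$ vanishes at $s$. Hence it is zero, as $S$ is connected. Base change to $\Spec k$ gives the claim.
\end{proof}

\subsection{Proofs of the main results.}

\begin{proof}[Proof of Theorem \ref{thmMain}]
We can assume $\dim X\geq 1$. For $L\in\Rig_\ell(X,r,m)$, choose an extension $\cL$ as in Lemma \ref{lemSpread} and a companion $\cG$ as in Theorem \ref{thmComp}. Put $\cE(L)=\cG_X$. This is a convergent $\Kb$-isocrystal of rank $r$. Lemma \ref{lemVan}, applied to $\End^0\cL$, gives
$$H^1(X,\End^0\cE(L))=0.$$

If $L$ and $L'$ are not isomorphic, then $H^0(X,\sHom(L,L'))=0$. Shrink $S$ so that both extend, and apply Lemma \ref{lemVan} to $\sHom(\cL,\cL')$. We get $\Hom(\cE(L),\cE(L'))=0$. Hence $L\mapsto\cE(L)$ is injective on isomorphism classes.

The local system $\det\cL$ is an eigenspace in the direct image of the constant sheaf under a cyclic \'etale cover of degree dividing $m$. By uniqueness of companions, $\det\cG$ is the corresponding eigenspace in the direct image of the constant $F$-isocrystal. Thus $\det\cE(L)$ is one of the rank one isocrystals $\delta_\chi$ attached in this way to the characters $\chi:\pi_1(X)\to\mu_m(\Kb)$. There are finitely many $\chi$, since $\pi_1(X)$ is topologically finitely generated \cite[X, 2.9]{SGA}.

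Let $N_\chi$ be the number of isocrystals in Theorem \ref{thmIsoc} for $\delta=\delta_\chi$. Then $|\Rig_\ell(X,r,m)|\le\sum_\chi N_\chi$, and the right side does not involve $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmUnif}]
Choose a geometric point $\bar\eta$ of the strict localization of $S$ at $\bar s$ that lies over a generic point of $S$. A local system on $\cX_{\bar s}$ extends over the strict localization, and so it gives a local system on $\cX_{\bar\eta}$. The specialization map $\pi_1(\cX_{\bar\eta})\to\pi_1(\cX_{\bar s})$ is surjective \cite[X, 2.4]{SGA}, and cohomology is preserved by smooth and proper base change. Hence $\Rig_\ell(\cX_{\bar s},r,m)$ injects into $\Rig_\ell(\cX_{\bar\eta},r,m)$.

The second set is unchanged by extensions of the algebraically closed ground field, and $S$ has finitely many generic points. At those of positive characteristic, apply Theorem \ref{thmMain}. At those of characteristic zero, the variety descends to a subfield of $\bC$. Its set $\Rig_\ell$ then injects into the set of isolated points of the variety of complex characters of rank $r$, with determinant of order dividing $m$, of the topological fundamental group. This is a finite set that does not depend on $\ell$.
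\end{proof}

\begin{proof}[Proof of Theorem \ref{thmOpen}]
We reduce to Theorem \ref{thmMain}. Apply de Jong's equivariant alteration theorem \cite[Theorem 7.3]{dJ} to the normalization of $\ol U$ in a normal closure of $k(Z)/k(U)$. It gives a smooth projective variety $Y$ with a faithful action of a finite group $G$, and a $G$-invariant alteration $Y\to\ol U$ factoring through $Z$, such that $k(Y)^G/k(U)$ is purely inseparable.

By \cite[Proposition 15]{Se}, $G$ acts freely on some smooth complete intersection $V$ of dimension $\ge 2$. Put $X=(Y\times V)/G$. It is a smooth projective variety. Since $V$ is simply connected, $\pi_1(X)$ is the fundamental group of the quotient stack $[Y/G]$, an extension of $G$ by $\pi_1(Y)$.

Choose a dense open $U_0\subset U$, with inverse image $Y_0\subset Y$, such that $G$ acts freely on $Y_0$ and $Y_0/G\to U_0$ is finite and radicial. Then $\pi_1(U_0)=\pi_1(Y_0/G)$ surjects onto $\pi_1(X)$, with the same kernel as $\pi_1(Y_0)\to\pi_1(Y)$. A local system $L$ as in the statement is trivial on this kernel, because its pullback extends to $Y$. So it defines an irreducible local system $L'$ on $X$, with $(\det L')^{\otimes m}$ trivial. Moreover $L'$ determines $L$, since $\pi_1(U_0)\to\pi_1(U)$ is surjective.

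It remains to show that $L'$ is cohomologically rigid. Let $c\in H^1(X,\End^0L')$. This group embeds into $H^1(U_0,\End^0L)$ by inflation. Let $D$ be any prime divisor of $\ol U$. The inertia group $I_D$ has finite image in $\pi_1(X)$: a subgroup of finite index is the inertia group of a discrete valuation of $k(Y)$, which has a center on the proper variety $Y$, and so it maps trivially to $\pi_1(Y)$. Hence $c$ restricts to zero on every $I_D$.

For the divisors $D$ meeting $U$, this says that the extension of local systems defined by $c$ is unramified at $D$. By purity of the branch locus, $c$ comes from $H^1(U,\End^0L)$. For the other divisors, it says that this class is in the kernel of (\ref{eqPar}). Hence $c=0$, and $L'\in\Rig_\ell(X,r,m)$.
\end{proof}

\begin{rmk}
The argument does not cover the rigid local systems that are not cohomologically rigid, which exist by \cite{dJEG}. The reason is that companions are known to preserve the dimension of $H^1(X,\End^0L)$, and this dimension does not decide whether such a local system is isolated. We also do not treat local systems on open varieties with infinite monodromy at infinity. These would require logarithmic versions of Sections \ref{secFam}--\ref{secIsoc}.
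\end{rmk}

\end{document}
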